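\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{statement}{}[section]
\newtheorem{theorem}[statement]{Theorem}
\newtheorem{lemma}[statement]{Lemma}
\newtheorem{proposition}[statement]{Proposition}
\newtheorem{corollary}[statement]{Corollary}

\def\NN{\mathbb N}
\def\RR{\mathbb R}
\def\FF{\mathbb F}
\def\UU{\mathcal U}
\def\one{\mathbf 1}
\def\supp{\operatorname{supp}}

\title{Separating polynomials and convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a superreflexive Banach space with an unconditional basis which has a
separating polynomial of degree four, but no convex separating polynomial of any degree.
Its norm is $C^3$-smooth, and no equivalent norm is four times Fr\'echet differentiable.
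Thus the hypothesis of Kurzweil's analytic approximation theorem does not yield an analytic
norm, or even a $C^\infty$-smooth one.
\end{abstract}

\section{Introduction}\label{sec:intro}

Separating polynomials go back to Kurzweil \cite{K}. A continuous polynomial $P$ on a real
Banach space is \emph{separating} if $P(0)=0$ and $\inf_{\|x\|=1}P(x)>0$. Kurzweil proved
that on a separable space with such a polynomial, every continuous function is a uniform
limit of real analytic functions. Later Deville \cite{D} showed that a space not containing
$c_0$ has a $C^\infty$-smooth bump if and only if it has a separating polynomial. For more
on this class of spaces see \cite{FPWZ,GJ} and the monographs \cite{DGZ,HJ}.

The standard examples are $L_p$ and the Schatten classes for even $p$, and $L_p(L_q)$ for
$q$ even and $p$ a multiple of $q$---see \cite{DGJ}. In all of them a power of the norm is a
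polynomial, so the separating polynomial is convex and the norm is analytic. This leads to
the following problem.
\begin{quote}
\emph{Does every space with a separating polynomial have a convex separating polynomial?
Does it at least have an equivalent analytic, or $C^\infty$-smooth, norm?}
\end{quote}
By Deville's theorem, the last question asks whether one can pass from a $C^\infty$-smooth
bump to a $C^\infty$-smooth norm in the absence of $c_0$. Haydon's tree spaces \cite{H2} show
that a smooth bump need not give a smooth norm, but they are non-separable and contain
$c_0$; the separable question is recorded as open in \cite{H1}. The approximation theorems
for norms in \cite{DFH,HT} do not help, because they start from a space which already has a
smooth norm. In the positive direction, a separating polynomial gives an equivalent norm
with modulus of smoothness of power type two \cite{FWZ}. To our knowledge, no space with a
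separating polynomial was known to lack a convex one. We show that all parts of the problem
have a negative answer.

\begin{theorem}\label{thm:main}
Let $d$ be a positive multiple of $4$ and let $0<\varepsilon<1$. There is a Banach space
$(X,\|\cdot\|)$ with a $1$-unconditional basis and the following properties.
\begin{enumerate}[\rm(i)]
\item There is a continuous $d$-homogeneous polynomial $P$ on $X$ such that
\[
(1-\varepsilon)\|x\|^d\le P(x)\le(1+\varepsilon)\|x\|^d\qquad(x\in X).
\]
\item The function $\|\cdot\|^d$ is $C^{d-1}$-smooth, and its derivative of order $d-1$ is
Lipschitz.
\item No continuous convex function $g\colon X\to\RR$ with $g(x)\to\infty$ as
$\|x\|\to\infty$ has a Taylor expansion of order $d$ at every point.
\end{enumerate}
In particular, $X$ has a separating polynomial but no convex separating polynomial, and no
equivalent norm on $X$ is $d$ times Fr\'echet differentiable away from the origin.
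\end{theorem}

By (ii), $X$ is uniformly smooth, hence superreflexive. By Kurzweil's theorem, its norm is a
uniform limit of analytic functions, and by (iii) none of these can be convex. The degree
$d=4$ is the least possible, since the even part of a separating polynomial of degree at
most three is the square of an equivalent Hilbert norm. Larger values of $d$ show that a
separating polynomial does not give a $C^\infty$-smooth norm even when a norm of a
prescribed finite order of smoothness is available.

\medskip

The norm is built with a device of Cobollo and H\'ajek \cite{CH}. To obtain G\^ateaux smooth
octahedral norms, they describe the unit ball at each stage by a convex profile which
vanishes below a small threshold and is a translate of $|t|$ slightly above it. They then
prove derivative estimates which do not depend on the stage and so survive in the
completion. We apply the same kind of profile to the masses that a vector gives to the lines
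of a finite geometry. Its flat part discards almost all the lines, and this makes the
derivative estimates independent of the stage.

The new point is that a polynomial can reproduce the effect of the threshold by
cancellation, while a convex polynomial cannot. Indeed, if $\sum A(x,y)t_x^2t_y^2$ is
convex, then the symmetric matrix $A$ has no negative entries. Our geometry lives on the
nilpotent group of class two attached to a graph, familiar from Mekler's work \cite{M}, and
the cancellation is checked by counting common neighbours as in \cite{KST}. Testing a Taylor
expansion on far away blocks at a minimum point is a standard technique---see
\cite{BF,D,DGZ}.

Our method does not decide whether every space with a separating polynomial has a
$C^2$-smooth or a $C^3$-smooth norm.

\medskip

We finish this section with notation and two known tools. Section \ref{sec:const} constructs
the space, and Corollary \ref{cor:poly} gives (i). Section \ref{sec:smooth} finds its exact
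order of smoothness: (ii) is proved in Subsection \ref{subsec:below}, and (iii) in
Subsection \ref{subsec:at}.

\subsection{Preliminaries and notation}

All Banach spaces are real. Throughout, $d$ and $\varepsilon$ are fixed and $r:=d/2$, an even
integer. We write $\check R$ for the symmetric multilinear form of a $j$-homogeneous
polynomial $R$. By polarization, $\|\check R\|\le \frac{j^j}{j!}\sup_{\|x\|\le1}|R(x)|$.
A function $g$ has a \emph{Taylor expansion of order $d$} at $x$ if
$g(x+h)=T(h)+o(\|h\|^d)$ for a continuous polynomial $T$ of degree at most $d$. This holds
whenever $g$ is $d$ times Fr\'echet differentiable at $x$, and it is preserved under
composition with a $C^\infty$-smooth function on $\RR$.

For a finite set $V$, a vector $\mu\in\RR^V$, a set $C\subset V$ and a symmetric matrix $A$
indexed by $V$, put
\[
\mu(C):=\sum_{x\in C}\mu_x,\qquad A[\mu]:=\sum_{x,y\in V}A(x,y)\mu_x\mu_y .
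\]
The cone of non-negative vectors is denoted by $\RR^V_+$.

Fix a convex non-decreasing $C^\infty$-smooth function $\theta\colon\RR\to[0,\infty)$ with
\[
\theta(t)=0\quad(t\le1),\qquad \theta(t)=t-2\quad(t\ge3).
\]
A symmetric mollification of $\max\{t-2,0\}$ will do. Notice that $t-2\le\theta(t)\le t$ for
$t\ge0$.

The first tool is essentially due to Pe\l czy\'nski \cite{P}.

\begin{lemma}\label{lem:vanish}
Let $(y_k)$ be a sequence in a Banach space equivalent to the canonical basis of $\ell_q$,
and let $R$ be a continuous $j$-homogeneous polynomial with $1\le j<q$. Then $R(y_k)\to0$.
\end{lemma}
\begin{proof}
Take independent random signs $\kappa^i_k$ for $i<j$, and put
$\kappa^j_k:=\pm\prod_{i<j}\kappa^i_k$, where $\pm$ is the sign of $R(y_k)$. For every finite
set $I\subset\NN$,
\[
\sum_{k\in I}|R(y_k)|
=\mathbb E\,\check R\Big(\sum_{k\in I}\kappa^1_ky_k,\dots,\sum_{k\in I}\kappa^j_ky_k\Big)
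\le c\,|I|^{j/q},
\]
with $c$ independent of $I$. Since $j/q<1$, the claim follows.
\end{proof}

The second is the following form of the Borwein--Preiss variational principle
\cite[Theorem 2.6]{BP}.

\begin{theorem}\label{thm:BP}
Let $\varphi$ be a continuous function, bounded below, on a Banach space. There are a
convergent sequence $(v_j)$ and numbers $\lambda_j\ge0$ with $\sum_j\lambda_j=\frac12$ such
that $\varphi+\sum_j\lambda_j\|\cdot-v_j\|^d$ attains its minimum.
\end{theorem}

\section{The construction of the norm}\label{sec:const}

The space $X$ will be an $\ell_d$-sum of spaces $E_m$, each of them a renorming of $\ell_r$.
We first describe the finite geometry behind $E_m$, then its unit ball, and finally the
polynomial.

Let $m\ge8$ be a power of $2$, put $s:=m^{26}$, and choose a prime $p>s$. Let
$(\sigma_{ij})_{i,j\le s}$ be the Sylvester--Hadamard matrix of order $s$. It is symmetric
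with entries $\pm1$, its square is $s$ times the identity, its trace is $0$, and its entries
add up to $s$. Hence
\begin{equation}\label{eq:had}
\big|\{(i,j):i\ne j,\ \sigma_{ij}=1\}\big|=\frac{s^2}{2},\qquad
\Big|\sum_{i\ne j}\sigma_{ij}t_it_j\Big|\le2\sqrt s\sum_it_i^2\quad(t\in\RR^s).
\end{equation}

Let $W$ be the vector space over $\FF_p$ with a basis $\{w_{ij}:i<j,\ \sigma_{ij}=-1\}$. For
these pairs put $w_{ji}:=-w_{ij}$, and for all remaining pairs, including those with $i=j$,
put $w_{ij}:=0$. The map $\omega(u,u'):=\sum_{i,j}u_iu'_jw_{ij}$ is bilinear and alternating
on $\FF_p^s$. Therefore $V:=\FF_p^s\times W$ is a finite group under
\[
(u,w)(u',w'):=\big(u+u',\,w+w'+\omega(u,u')\big),
\]
with $(u,w)^{-1}=(-u,-w)$. The projection $\pi\colon V\to\FF_p^s$ is a homomorphism. Let
$e_1,\dots,e_s$ be the canonical basis of $\FF_p^s$. For $c\in\FF_p\setminus\{0\}$ and
$i\ne j$, put
\[
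a_i(c):=(ce_i,0),\qquad
g_{ij}(c):=a_i(c)^{-1}a_j(c)=\big(c(e_j-e_i),\,-c^2w_{ij}\big).
\]
We have $g_{ij}(c)^{-1}=g_{ji}(c)$ and $g_{ji}(-c)=(c(e_j-e_i),c^2w_{ij})$. So the set of all
the $g_{ij}(c)$ is
\[
\Sigma=\big\{\big(c(e_j-e_i),\,\pm c^2w_{ij}\big):\ i\ne j,\ c\ne0\big\},
\]
and every vector of $\pi(\Sigma)$ has at most two preimages in $\Sigma$.

Call $x,y\in V$ \emph{neighbours} if $x^{-1}y\in\Sigma$. Define a matrix $S$ by
\[
S(x,y):=\sigma_{ij}\ \text{ if }x^{-1}y=g_{ij}(c),\qquad
S(x,y):=0\ \text{ if }x^{-1}y\notin\Sigma.
\]
It is well defined and symmetric, since $\{i,j\}$ is the support of $\pi(x^{-1}y)$. We will
use two kinds of subsets of $V$.

\begin{itemize}
\item A \emph{line} is a left coset of one of the subgroups
$H_{ij}:=\{(c(e_j-e_i),0):c\in\FF_p\}$, where $i\ne j$ and $\sigma_{ij}=1$. It has $p$
points, and $S(x,y)=1$ for any two distinct ones.
\item A \emph{simplex} is a set $\Delta(x,c):=\{xa_i(c):1\le i\le s\}$, where $x\in V$ and
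$c\ne0$. It has $s$ points, and $S(xa_i(c),xa_j(c))=\sigma_{ij}$ for $i\ne j$.
\end{itemize}

Lines and simplices will be called \emph{cells}. Thus $S$ is positive on each line, while on
each simplex its positive and negative entries almost cancel. The next lemma says that, apart
from the cells, the graph is sparse.

\begin{lemma}\label{lem:geometry}
Let $y,z\in V$ be distinct.
\begin{enumerate}[\rm(a)]
\item At most three cells contain both $y$ and $z$.
\item Two distinct cells have at most two common points.
\item With at most $36$ exceptions, every common neighbour of $y$ and $z$ lies in a cell which
contains $y$ and $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $y,z$ lie in a cell, then $\pi(y^{-1}z)=c(e_j-e_i)$, and this determines $(i,j,c)$ up
to the change to $(j,i,-c)$. The cell can only be $yH_{ij}$, $\Delta(ya_i(c)^{-1},c)$ or
$\Delta(ya_j(-c)^{-1},-c)$.

(b) Let $y,z,z'$ be three distinct points of a cell. If it is a line, then $\pi(y^{-1}z)$ and
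$\pi(y^{-1}z')$ have the same support $\{i,j\}$, and the line is $yH_{ij}$. If it is a simplex
$\Delta(x,c)$ and $y=xa_i(c)$, then the two supports meet exactly in $i$, and both vectors
have $i$-th coordinate $-c$. This determines $i$, $c$ and $x$. So three points lie in at most
one cell.

(c) By left invariance, we may assume that $y$ is the identity $1$ of $V$. A common neighbour
is an $x\in\Sigma$ such that $x':=x^{-1}z\in\Sigma$. Let $I$ and $I'$ be the supports of
$\pi(x)$ and $\pi(x')$. Both have two elements, and $\pi(z)=\pi(x)+\pi(x')$.

\smallskip
\emph{Case 1: $I\ne I'$ and $I\subset\supp\pi(z)$.} Write $I=\{i,j\}$ with $i\notin I'$. Then
$\pi(x)=\pi(z)_i\,(e_i-e_j)$. The support of $\pi(z)$ has at most four elements, so there are
at most $12$ possibilities for $\pi(x)$, and at most $24$ for $x$.

\smallskip
\emph{Case 2: $I\ne I'$ and $I\not\subset\supp\pi(z)$.} Then a coordinate $k\in I\cap I'$
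cancels. So there are distinct $i,j,k$ and signs $\kappa,\kappa'$ such that
\[
x=\big(c(e_k-e_i),-\kappa c^2w_{ik}\big),\qquad
x'=\big(c(e_j-e_k),-\kappa'c^2w_{kj}\big).
\]
As $\omega(e_k-e_i,e_j-e_k)=w_{ik}+w_{kj}-w_{ij}$, we obtain
\[
z=\big(c(e_j-e_i),\,-c^2w_{ij}+c^2w\big),\qquad
w:=(1-\kappa)w_{ik}+(1-\kappa')w_{kj}.
\]
Given $z$, there are two possibilities for $(i,j,c)$, and each determines $w$. If $w=0$, then
both summands of $w$ vanish. Hence $x=g_{ik}(c)$ and $z=g_{ij}(c)$, so $1,x,z$ lie in the
simplex $\Delta(a_i(c)^{-1},c)$. If $w\ne0$, then $k$ is the only index outside $\{i,j\}$
which occurs in the expansion of $w$ in the basis of $W$. This leaves at most two
possibilities for $\pi(x)$, and at most $4$ for $x$.

\smallskip
\emph{Case 3: $I=I'=\{i,j\}$ with $i<j$.} Write
\[
x=\big(c(e_j-e_i),\kappa c^2w_{ij}\big),\qquad x'=\big(c'(e_j-e_i),\kappa'c'^2w_{ij}\big),
\]
with signs $\kappa,\kappa'$. Then $z=(\alpha(e_j-e_i),\beta w_{ij})$, where $\alpha=c+c'$ and
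$\beta=\kappa c^2+\kappa'c'^2$. If $\sigma_{ij}=1$, then $1,x,z$ lie in the line $H_{ij}$.
Suppose that $\sigma_{ij}=-1$. Since $z\ne1$, we have $(\alpha,\beta)\ne(0,0)$, and $z$
determines $i,j,\alpha,\beta$. Moreover,
\[
\kappa c^2+\kappa'(\alpha-c)^2=\beta .
\]
If $\kappa=\kappa'$, this is a quadratic equation for $c$ with leading coefficient $\pm2\ne0$.
If $\kappa=-\kappa'$, it reads $\kappa\alpha(2c-\alpha)=\beta$, which forces $\alpha\ne0$ and
determines $c$. So there are at most $8$ possibilities for $x$.

\smallskip
Altogether there are at most $24+4+8=36$ exceptions.
\end{proof}

We can now define the unit ball. Put
\[
\eta:=m^{-5},\qquad f(t):=\eta\,\theta(t/\eta).
\]
Then $f$ vanishes on $[0,\eta]$, and
\begin{equation}\label{eq:profile}
t-2\eta\le f(t)\le t,\qquad 0\le t^2-f(t)^2\le4\eta t\qquad(t\ge0).
\end{equation}
For $\mu\in\RR^V_+$, let
\begin{equation}\label{eq:Psi}
\Psi(\mu):=m^{24}\|\mu\|_2^2+m^{-2}\|\mu\|_1^2+\sum_{L\text{ line}}f(\mu(L))^2,
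\end{equation}
and let $N(\mu):=\inf\{t>0:\Psi(\mu/t)\le1\}$. The function $\Psi$ is continuous, convex,
non-decreasing in each coordinate, and it vanishes only at $0$. Hence $N$ is positively
homogeneous, and $N(\mu)=1$ exactly when $\Psi(\mu)=1$.

Let $E_m$ be the vector space $\ell_r(V\times\NN)$, with unit vectors $u_{v,n}$. For
$\xi\in E_m$ define $\mu(\xi)\in\RR^V_+$ and $\Phi(\xi)$ by
\[
\mu(\xi)_v:=\sum_{n}\xi_{v,n}^{\,r},\qquad \Phi(\xi):=\Psi(\mu(\xi)).
\]
Since $r$ is even, each $\mu(\cdot)_v$ is a convex $r$-homogeneous polynomial. So $\Phi$ is
convex, $C^\infty$-smooth and invariant under changes of signs. We equip $E_m$ with the
Minkowski functional of $\{\Phi\le1\}$. This is a norm equivalent to the $\ell_r$-norm, and
\begin{equation}\label{eq:norm}
\|\xi\|^d=N(\mu(\xi))^2\qquad(\xi\in E_m).
\end{equation}

Finally, let $\mathcal M$ be the set of all powers of two $m\ge\max\{8,4/\varepsilon\}$, and put
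\[
X:=\Big(\bigoplus_{(m,k)\in\mathcal M\times\NN}E_m\Big)_{\ell_d}.
\]
Thus each $E_m$ is repeated infinitely many times. The unit vectors of all the summands form
a $1$-unconditional basis of $X$.

Given $\mu\in\RR^V_+$, call a cell $C$ \emph{heavy} if $\mu(C)>\eta$. Only heavy lines
contribute to \eqref{eq:Psi}. The following bound will be used both for the polynomial and for
the smoothness of the norm.

\begin{lemma}\label{lem:heavy}
If $\Psi(\mu)\le1$, then there are fewer than $2m^6$ heavy cells, and the sum of their masses
is at most $2m$.
\end{lemma}
\begin{proof}
We have $\|\mu\|_1\le m$ and $\|\mu\|_\infty\le\|\mu\|_2\le m^{-12}$. By Lemma
\ref{lem:geometry}(b), any family $\mathcal F$ of at most $2m^6$ cells satisfies
\[
\sum_{C\in\mathcal F}\mu(C)\le\|\mu\|_1+\binom{|\mathcal F|}{2}\cdot2m^{-12}\le m+4\le2m .
\]
For a family of exactly $2m^6$ heavy cells, the left-hand side would exceed $2m^6\eta=2m$.
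\end{proof}

\subsection{The separating polynomial}

We now show that the last term of \eqref{eq:Psi} is close to a quadratic form on the set
$\{\Psi\le1\}$.

\begin{proposition}\label{prop:cancel}
If $\mu\in\RR^V_+$ and $\Psi(\mu)\le1$, then
\[
\Big|S[\mu]-\sum_{L\text{ line}}f(\mu(L))^2\Big|\le\frac4m .
\]
\end{proposition}
\begin{proof}
Recall that $\|\mu\|_1\le m$ and $\|\mu\|_\infty\le\|\mu\|_2\le m^{-12}$. Call an ordered pair
of neighbours \emph{light} if no heavy cell contains both points. Split
$S[\mu]=S_1+S_2$, where $S_1$ is the sum over the light pairs.

Let $\Gamma(y)$ be the set of all $x$ such that $(x,y)$ is light. If $y\ne z$ and a point
$x\in\Gamma(y)\cap\Gamma(z)$ lies in a cell with $y$ and $z$, then this cell is not heavy. So
Lemma \ref{lem:geometry}(a) and (c) give
\[
\mu\big(\Gamma(y)\cap\Gamma(z)\big)\le3\eta+36m^{-12}\le4\eta\qquad(y\ne z).
\]
By the Cauchy--Schwarz inequality and the symmetry of the relation,
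\begin{align*}
S_1^2&\le\Big(\sum_x\mu_x\,\mu(\Gamma(x))\Big)^2
\le m\sum_x\mu_x\,\mu(\Gamma(x))^2\\
&=m\sum_{y,z}\mu_y\mu_z\,\mu\big(\Gamma(y)\cap\Gamma(z)\big)
\le m\big(m\cdot m^{-24}+m^2\cdot4\eta\big)\le5m^{-2}.
\end{align*}
Hence $|S_1|\le3/m$.

We turn to $S_2$. Let $\mathcal H$ be the family of heavy cells, and let $\mu|_C$ be the vector
which agrees with $\mu$ on $C$ and is zero elsewhere. The sum
$\sum_{C\in\mathcal H}S[\mu|_C]$ differs from $S_2$ only because a pair may lie in several
heavy cells. By Lemmas \ref{lem:geometry}(b) and \ref{lem:heavy},
\[
\Big|S_2-\sum_{C\in\mathcal H}S[\mu|_C]\Big|
\le\sum_{\substack{C,C'\in\mathcal H\\ C\ne C'}}\mu(C\cap C')^2
\le(2m^6)^2(2m^{-12})^2=16m^{-12}.
\]
For a simplex $C$, \eqref{eq:had} gives $|S[\mu|_C]|\le2\sqrt s\,m^{-24}=2m^{-11}$. For a line
$C$, we have $|S[\mu|_C]-\mu(C)^2|\le\|\mu\|_2^2\le2m^{-11}$. There are fewer than $2m^6$
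heavy cells, so
\[
\Big|\sum_{C\in\mathcal H}S[\mu|_C]-\sum_{L\text{ heavy line}}\mu(L)^2\Big|\le4m^{-5}.
\]
Lastly, by \eqref{eq:profile} and Lemma \ref{lem:heavy},
\[
0\le\sum_{L\text{ heavy line}}\mu(L)^2-\sum_{L\text{ line}}f(\mu(L))^2
\le4\eta\cdot2m=8m^{-4}.
\]
Since $16m^{-12}+4m^{-5}+8m^{-4}\le1/m$, the four errors add up to at most $4/m$.
\end{proof}

\begin{corollary}\label{cor:poly}
The space $X$ satisfies Theorem \ref{thm:main}{\rm(i)}.
\end{corollary}
\begin{proof}
For $\xi\in E_m$ put
\[
P_m(\xi):=m^{24}\sum_v\mu(\xi)_v^2+m^{-2}\Big(\sum_v\mu(\xi)_v\Big)^2+S[\mu(\xi)].
\]
This is a continuous $d$-homogeneous polynomial. If $\|\xi\|=1$, then $\Psi(\mu(\xi))=1$, and
Proposition \ref{prop:cancel} gives $|P_m(\xi)-1|\le4/m\le\varepsilon$. In particular, the
norms $\|\check P_m\|$ are bounded independently of $m$. By H\"older's inequality,
$P(x):=\sum_{m,k}P_m(x_{m,k})$ is a continuous $d$-homogeneous polynomial on $X$, and it
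satisfies the required inequalities.
\end{proof}

\section{Smoothness of the space}\label{sec:smooth}

We first estimate the derivatives of the norms of the spaces $E_m$, uniformly in $m$, and pass
to the sum. Then we show that one more derivative, for any renorming, would produce
non-negative matrices comparable to $N^2$ uniformly in $m$, and that such matrices do not
exist.

\subsection{Order $d-1$: the norm is smooth}\label{subsec:below}

In this subsection, $K$ stands for constants which depend only on $d$ and $\theta$, and which
may change from line to line.

\begin{lemma}\label{lem:derivatives}
The function $\nu:=\|\cdot\|^d$ is $C^\infty$-smooth on $E_m\setminus\{0\}$, and
\[
\|D^j\nu(\xi)\|\le K\|\xi\|^{d-j}\qquad(\xi\ne0,\ 1\le j\le d).
\]
\end{lemma}
\begin{proof}
Let $\|\xi\|=1$, $\|h\|\le1$ and $1\le j\le d$. We claim that
\begin{equation}\label{eq:DPhi}
|D^j\Phi(\xi)(h,\dots,h)|\le K .
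\end{equation}
The first two terms of \eqref{eq:Psi} contribute to $\Phi$ a $d$-homogeneous polynomial which
is bounded by $1$ on the unit ball. Polarization takes care of them.

For the third term, consider $\phi(y):=\theta(\|y\|_r^r)^2$ on $\ell_r$. It vanishes for
$\|y\|_r\le1$, its derivatives are bounded on bounded sets, and for $\|y\|_r^r\ge3$ it agrees
with a polynomial of degree $d$. Hence $\|D^j\phi(y)\|\le K\|y\|_r^{d-j}$ for all $y$. The
function
\[
y\mapsto f(\|y\|_r^r)^2=\eta^2\phi(\eta^{-1/r}y)
\]
satisfies the same estimate with the same constant, because $d=2r$. Moreover, all its
derivatives vanish where $\|y\|_r^r\le\eta$.

Write $y_L$ for the restriction of $y\in E_m$ to $L\times\NN$, and let $\mathcal L$ be the
family of lines which are heavy for $\mu(\xi)$. The contribution of the third term to
\eqref{eq:DPhi} is then at most
\[
K\sum_{L\in\mathcal L}\|\xi_L\|_r^{d-j}\|h_L\|_r^j
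\le K\sum_{L\in\mathcal L}\big(\|\xi_L\|_r^d+\|h_L\|_r^d\big).
\]
By Lemma \ref{lem:heavy}, $|\mathcal L|<2m^6$. So for every $y$ in the unit ball of $E_m$,
\eqref{eq:profile} gives
\[
\sum_{L\in\mathcal L}\|y_L\|_r^d
\le\sum_{L\in\mathcal L}\big(f(\|y_L\|_r^r)+2\eta\big)^2
\le2\Phi(y)+8\eta^2|\mathcal L|\le3 .
\]
This proves \eqref{eq:DPhi}. By polarization, $\|D^j\Phi(\xi)\|\le K$.

By convexity, $D\Phi(\xi)(\xi)\ge\Phi(\xi)-\Phi(0)=1$. The implicit function theorem now shows
that the norm is $C^\infty$-smooth away from the origin. For small $t$, the number
$\tau(t):=\|\xi+th\|^{-1}$ solves $\Phi(\tau(\xi+th))=1$. At $(t,\tau)=(0,1)$, the partial
derivatives of the left-hand side up to order $d$ are bounded by $K$, and the derivative in
$\tau$ is at least $1$. Implicit differentiation bounds the first $d$ derivatives of $\tau$ at
$0$ by $K$, and hence also those of $\nu(\xi+th)=\tau(t)^{-d}$. Polarization and homogeneity
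finish the proof.
\end{proof}

\begin{corollary}\label{cor:smooth}
The space $X$ satisfies Theorem \ref{thm:main}{\rm(ii)}.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:derivatives}, $\nu$ is $C^{d-1}$-smooth on the whole of $E_m$, with
derivatives equal to zero at the origin, and $D^{d-1}\nu$ is $K$-Lipschitz. Enumerate the
summands of $X$, write $x=(x_n)$, and put $F_k(x):=\sum_{n\le k}\|x_n\|^d$ for $k\ge0$. By
H\"older's inequality, $D^{d-1}F_k$ is $K$-Lipschitz for every $k$, and
\[
\|D^jF_l(x)-D^jF_k(x)\|\le K\Big(\sum_{n>k}\|x_n\|^d\Big)^{1-j/d}\qquad(l>k,\ 0\le j<d).
\]
So for each $j<d$ the sequence $D^jF_k(x)$ converges in norm, and it is bounded uniformly for
$x$ in bounded sets. For $j\le d-2$ and $\|h\|\le1$, it follows that
\[
\|D^jF_k(x+h)-D^jF_k(x)-D^{j+1}F_k(x)(h)\|\le K(1+\|x\|)^d\|h\|^2
\]
for all $k$. Letting $k\to\infty$, we see that the limits are the successive derivatives of
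$\|\cdot\|^d$. The last of them is $K$-Lipschitz.
\end{proof}

\subsection{Order $d$: no coercive convex function is smooth}\label{subsec:at}

The obstruction comes from the fact that the simplices cover all pairs of points of the lines
evenly, although $N$ is much smaller on simplices than on lines, relative to their size.

\begin{lemma}\label{lem:matrix}
Let $A$ be a symmetric matrix indexed by $V$ with non-negative entries, and let $a,b>0$ satisfy
\[
aN(\mu)^2\le A[\mu]\le bN(\mu)^2\qquad(\mu\in\RR^V_+).
\]
Then $b/a\ge m^2/48$.
\end{lemma}
\begin{proof}
For every point $v$, line $L$ and simplex $\Delta$, we have
\begin{equation}\label{eq:three}
N(\one_{\{v\}})\le2m^{12},\qquad N(\one_L)\ge\frac p2,\qquad N(\one_\Delta)\le\frac{2s}m .
\end{equation}
Indeed, let $\mu$ be $\frac12m^{-12}\one_{\{v\}}$ or $\frac m{2s}\one_\Delta$. Each of the
first two terms of $\Psi(\mu)$ is at most $\frac14$. No line is heavy, because a line meets
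$\Delta$ in at most two points. So $\Psi(\mu)\le1$. On the other hand,
$\Psi(\frac2p\one_L)\ge f(2)^2>1$.

For $i\ne j$ with $\sigma_{ij}=1$, consider the average
\[
\gamma_{ij}:=\frac1{|V|(p-1)}\sum_{x\in V}\sum_{c\ne0}A\big(x,xg_{ij}(c)\big)\ge0 .
\]
We first average over the lines $xH_{ij}$, $x\in V$. The off-diagonal part of
$A[\one_{xH_{ij}}]$ has mean $p(p-1)\gamma_{ij}$. By \eqref{eq:three}, the diagonal part is at
most $4bpm^{24}\le4bp^2m^{-2}$, and the total is at least $ap^2/4$. Therefore
\begin{equation}\label{eq:gamma}
\gamma_{ij}\ge\frac a4-\frac{4b}{m^2}.
\end{equation}

Next we average over the simplices $\Delta(x,c)$, $x\in V$, $c\ne0$. Since
$xa_j(c)=xa_i(c)g_{ij}(c)$, the entry $A(xa_i(c),xa_j(c))$ has mean $\gamma_{ij}$ whenever
$i\ne j$ and $\sigma_{ij}=1$. All the other entries are non-negative and may be dropped. By
\eqref{eq:three}, \eqref{eq:had} and \eqref{eq:gamma},
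\[
\frac{4bs^2}{m^2}\ge\sum_{\substack{i\ne j\\ \sigma_{ij}=1}}\gamma_{ij}
\ge\frac{s^2}2\Big(\frac a4-\frac{4b}{m^2}\Big).
\]
This is the same as $a\le48b/m^2$.
\end{proof}

From now on, $\UU$ is a free ultrafilter on $\NN$.

\begin{proposition}\label{prop:noform}
Let $Q$ be a convex $d$-homogeneous polynomial on $E_m$, and let $a,b>0$ satisfy
$a\|\xi\|^d\le Q(\xi)\le b\|\xi\|^d$ for all $\xi$. Then $b/a\ge m^2/48$.
\end{proposition}
\begin{proof}
Identify $V$ with $\{1,\dots,l\}$. For $t\in\RR^V$, let
\[
q(t):=\lim_{n_1,\UU}\cdots\lim_{n_l,\UU}Q\Big(\sum_vt_vu_{v,n_v}\Big).
\]
Then $q$ is a convex $d$-homogeneous polynomial. Writing $t^r:=(t_v^r)_v$, we get from
\eqref{eq:norm} that $aN(t^r)^2\le q(t)\le bN(t^r)^2$.

The coefficient of $\prod_vt_v^{j_v}$ in $q$ is a multiple of the iterated limit of the values
of $\check Q$ at the tuple in which each $u_{v,n_v}$ appears $j_v$ times. Suppose that
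$0<j_v<r$ for some $v$. Fix $n_1,\dots,n_{v-1}$ and take the limits in $n_{v+1},\dots,n_l$. What
remains is a continuous $j_v$-homogeneous polynomial on $E_m$, evaluated at $u_{v,n_v}$. The
sequence $(u_{v,n})_n$ is equivalent to the basis of $\ell_r$, so the limit in $n_v$ is zero by
Lemma \ref{lem:vanish}. Hence the coefficient vanishes.

As $d=2r$, only the monomials $t_v^{2r}$ and $t_v^rt_{v'}^r$ are left. In other words,
$q(t)=A[t^r]$ for a symmetric matrix $A$. Every $\mu\in\RR^V_+$ is of the form $t^r$, so $A$
satisfies the inequalities of Lemma \ref{lem:matrix}. In particular, its diagonal is positive.
For $v\ne v'$, the function
\[
\tau\mapsto q\big(\one_{\{v\}}+\tau\one_{\{v'\}}\big)=A(v,v)+2A(v,v')\tau^r+A(v',v')\tau^{2r}
\]
is convex and even, so it has a minimum at $0$. This forces $A(v,v')\ge0$, and Lemma
\ref{lem:matrix} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
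Parts (i) and (ii) are Corollaries \ref{cor:poly} and \ref{cor:smooth}. For (iii), suppose that
$g$ is continuous and convex, tends to infinity at infinity, and has a Taylor expansion of
order $d$ at every point. By convexity, $g$ grows at least linearly. So
$F:=(\theta\circ g)^{d+1}$ is a continuous convex function with Taylor expansions of order $d$
everywhere, and $F-\|\cdot\|^d$ is bounded below. By Theorem \ref{thm:BP}, a function of the
form
\begin{equation}\label{eq:min}
F-\|\cdot\|^d+\sum_j\lambda_j\|\cdot-v_j\|^d,\qquad
\lambda_j\ge0,\quad\sum_j\lambda_j=\tfrac12,
\end{equation}
with $(v_j)$ bounded, attains its minimum at some $x_0\in X$. Write
\begin{equation}\label{eq:taylor}
F(x_0+y)-F(x_0)=T_1(y)+\dots+T_d(y)+o(\|y\|^d),
\end{equation}
where $T_j$ is a continuous $j$-homogeneous polynomial. Choose $b>0$ such that
$|T_d|\le b\|\cdot\|^d$. Notice that $x_0$ and $b$ have been chosen without reference to any
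$m$.

Now fix $m\in\mathcal M$, and let $J_k\colon E_m\to X$ be the isometry onto the $k$-th copy of
$E_m$. For $y\in X$ and $\xi\in E_m$, we have $\|y+J_k\xi\|^d\to\|y\|^d+\|\xi\|^d$ as
$k\to\infty$. Comparing the values of \eqref{eq:min} at $x_0+J_k\xi$ and at $x_0$, and using
dominated convergence, we obtain
\begin{equation}\label{eq:lower}
\varphi(\xi):=\lim_{k,\UU}\big(F(x_0+J_k\xi)-F(x_0)\big)\ge\tfrac12\|\xi\|^d .
\end{equation}
The function $\varphi$ is finite and convex on a ball around the origin of $E_m$. Put
\[
Q(\xi):=\lim_{k,\UU}T_d(J_k\xi).
\]
This is a $d$-homogeneous polynomial on $E_m$ with $|Q|\le b\|\cdot\|^d$.

For $\xi\ne0$, the sequence $(J_k\xi)_k$ is equivalent to the basis of $\ell_d$. By Lemma
\ref{lem:vanish}, $T_j(J_k\xi)\to0$ for $1\le j<d$. The remainder in \eqref{eq:taylor} is
controlled by $\|y\|$ alone, so $\varphi(\xi)=Q(\xi)+o(\|\xi\|^d)$. Consequently
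\[
Q(\xi)=\lim_{t\to0^+}t^{-d}\varphi(t\xi)\qquad(\xi\in E_m).
\]
Thus $Q$ is convex, and $Q\ge\frac12\|\cdot\|^d$ by \eqref{eq:lower}. Proposition
\ref{prop:noform} gives $2b\ge m^2/48$. This cannot hold for every $m\in\mathcal M$, and (iii) is
proved.

It remains to check the last two assertions. A convex separating polynomial $R$ would satisfy
$R(x)\ge c\|x\|$ for some $c>0$ and all $\|x\|\ge1$, contrary to (iii). If an equivalent norm
$|\cdot|$ were $d$ times Fr\'echet differentiable away from the origin, then
$g:=\theta(|\cdot|)$, which vanishes near the origin, would contradict (iii) as well.
\end{proof}

\end{document}
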